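\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}

\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The residue invariant]{The residue invariant and the classification of integrable perturbations of the Hopf equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

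\begin{abstract}
We give a complete invariant of integrable Hamiltonian perturbations of the Hopf equation, with no assumption on the dispersion. If poles along $u_{xx}=0$ are allowed, the invariant takes arbitrary values, and we obtain a full classification. In a stable range, every value is attained by a polynomial perturbation. Using the Madsen--Weiss theorem, we show that each perturbation with constant coefficients in this range is equivalent to the double ramification hierarchy of a unique system of classes on the moduli spaces of curves.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to classify the integrable Hamiltonian perturbations of the Hopf equation $u_t=uu_x$. We attach to each of them a formal series $F(u,u_{xx},u_{xxxx},\dots;\eps)$ in the even derivatives of $u$, which we call the \emph{residue invariant}, and we prove three facts about it. Two perturbations are equivalent if and only if their invariants coincide. Among the perturbations that are regular on strictly convex functions, every value of the invariant occurs. Finally, in a range that matches Harer's stable range up to an additive constant, every value occurs for a polynomial perturbation. Those with constant coefficients all come from the moduli spaces of curves, and their free parameters at order $\eps^{2g}$ form the space $\bigoplus_{3k+9\le g}H_{2k}(\cM_g)$.

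The master relation of Blot, Sauvaget, and Shadrin~\cite{BSS}, together with~\cite{BLS}, shows that the Dubrovin--Zhang hierarchy of a partial cohomological field theory is polynomial and is equivalent to Buryak's double ramification hierarchy~\cite{Bur}. We are concerned with the converse problem in rank one: which integrable hierarchies exist, when are two of them equivalent, and do they come from $\oM_{g,n}$? Dubrovin~\cite{Dub} classified the Hamiltonian perturbations up to order $\eps^4$. The Hodge universality conjecture of Dubrovin, Liu, Yang, and Zhang~\cite{DLYZ} predicts one parameter in each genus for the tau-symmetric ones; see also~\cite{ALM,BR}. Hern\'andez Iglesias~\cite{HI} proved it at nonzero dispersion. Our results need no such hypothesis. They show that at zero dispersion the number of parameters in genus $g$ is at least $\sum_{3k+9\le g}p(k)$, where $p$ is the partition function, and so it grows faster than any polynomial. We do not determine which invariants outside the stable range belong to polynomial perturbations.

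The proof starts from quasi-triviality, due for polynomial perturbations to Liu and Zhang~\cite{LZ}: a perturbation can be removed by a transformation with poles along $u_x=0$. The new step is to take the residue of its generator at an extremum of $u$. There the Hopf flows act freely on jets, and the even functions form a slice. On the geometric side, we borrow from Pandharipande and Zvonkine~\cite{PZ} the idea of modifying a field theory by classes that vanish on the boundary. The use of homological stability goes back to Teleman~\cite{Tel}, who applies it to classes of small codimension, whereas we apply it to classes of small dimension.

\section{The residue invariant}

\subsection{Definition}

\subsubsection{Perturbations}
Let $\cO$ be $\CC[u]$, or $\CC[[u]]$, or the ring of smooth complex functions on an interval containing $0$. We consider the rings
\begin{align}
\cA\coloneqq\cO[u_1,u_2,\dots],\qquad \cA'\coloneqq\cA[u_1^{-1}],\qquad \cB\coloneqq\cA[u_2^{-1}],\qquad \cC\coloneqq\cA[u_1^{-1},u_2^{-1}].
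\end{align}
They are graded by $\deg u_m=m$ and carry the derivation $\partial=\sum_{m\ge0}u_{m+1}\partial/\partial u_m$, where $u_0=u$. The kernel of $\partial$ is $\CC$. We write $\int P$ for the class of $P$ in $\cC/\partial\cC$. If $R$ is one of the four rings, $\Lambda_m(R)$ denotes the image in $\cC/\partial\cC$ of its degree $m$ part $R_m$. The Poisson bracket is $\{K,L\}=\int\frac{\delta K}{\delta u}\,\partial\frac{\delta L}{\delta u}$. The \emph{Hopf hierarchy} $h$ is the commuting family $h_f=\int f(u)$, $f\in\CC[u]$.

A \emph{convex perturbation} is a linear map
\begin{align}
\CC[u]\ni f\longmapsto H_f=h_f+\sum_{d\ge2}\eps^dH_{f,d},\qquad H_{f,2}\in\Lambda_2(\cA),\quad H_{f,d}\in\Lambda_d(\cB),
\end{align}
such that $\{H_f,H_{\tilde f}\}=0$ for all $f,\tilde f$. It is \emph{polynomial} if $H_{f,d}\in\Lambda_d(\cA)$ for all $f,d$. There is no term of order $\eps$, as $\Lambda_1(\cA)=0$. The \emph{main Hamiltonian} is $H_{u^3/6}$. The perturbation has \emph{constant coefficients} if each $H_{u^3/6,d}$ has a density independent of $u$.

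Let $\mathfrak g$ be the Lie algebra of series $K=\sum_{d\ge2}\eps^dK_d$ with $K_d\in\Lambda_{d-1}(\cC)$ and
\begin{align}
K_2=\int s(u)\,u_2/u_1,\qquad s\in\cO,\quad s(0)=0.
\end{align}
The group $\exp\mathfrak g$ acts on families of Hamiltonians by $e^KH_f\coloneqq\exp(\{K,\cdot\})H_f$. Let $\mathfrak g(\cA')$ be the subalgebra of series with densities in $\cA'$. For $R=\cA,\cB$, let $\mathfrak g(R)$ be the subalgebra of series with $K_2=0$ and with densities in $R$. Two perturbations are \emph{equivalent over $R$} if they are related by $\exp\mathfrak g(R)$. For $R=\cA$ this is equivalence by canonical Miura transformations.

\subsubsection{Residues}
We set
\begin{align}
\cZ\coloneqq\cO[u_2^{\pm1},u_3,u_4,\dots]\cong\cB/(u_1),\qquad \cE\coloneqq\cO[u_2^{\pm1},u_4,u_6,\dots],
\end{align}
and we denote by $\Phi\mapsto\Phi|_\ev$ the map $\cZ\to\cE$ that sets $u_3=u_5=\dots=0$. Substituting the formal function $u(x)=u+\sum_{m\ge2}u_mx^m/m!$ and its derivatives gives a homomorphism $\cC\to\cZ((x))$ that turns $\partial$ into $d/dx$. Let $\Res\colon\cC\to\cZ$ be the coefficient of $x^{-1}$. It vanishes on $\cB+\partial\cC$, and $\Res(\Psi/u_1)=(\Psi/u_2)|_{u_1=0}$ for $\Psi\in\cB$. For $\Phi\in\cZ$ we put
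\begin{align}
K_\Phi\coloneqq\int\Phi\,u_2/u_1,\qquad\text{so that}\qquad\Res K_\Phi=\Phi .
\end{align}
For $\Psi\in\cB$ and $m\ge2$ we have $(m-1)\int\Psi u_1^{-m}=\int\partial(\Psi/u_2)\,u_1^{1-m}$. Every pole can thus be reduced to a simple one, and
\begin{align}\label{eq:split}
\Lambda_m(\cC)=\Lambda_m(\cB)\oplus\{K_\Phi:\Phi\in\cZ_{m-1}\}.
\end{align}

Let $\mathfrak z$ be the space of series $\Phi=\sum_{d\ge2}\eps^d\Phi_d$ with $\Phi_d\in\cZ_{d-2}$, $\Phi_2\in\cO$, and $\Phi_2(0)=0$. Let $\mathfrak e$ be the space defined in the same way with $\cE$ in place of $\cZ$. Its elements contain only even powers of $\eps$. The residue invariant will take values in $\mathfrak e$.

\subsubsection{The stable range}
The \emph{length} of a monomial $\varphi(u)\prod_{m\ge1}u_m^{e_m}$ is $\sum_m e_m$. We write $\ell(P)\ge r$ if all monomials of $P$ have length at least $r$, and we use the same notation for a functional that has such a density. Neither $\partial$ nor $\Res$ lowers the length. The variational derivative lowers it by at most $1$, so the bracket lowers the sum of the lengths by at most $2$.

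A series in $\mathfrak g$, $\mathfrak z$, or $\mathfrak e$ is \emph{stable} if its coefficient of $\eps^d$ satisfies $\ell\ge2+d/3$ for every $d$. The stable elements of $\mathfrak g$ form a Lie subalgebra. A perturbation is \emph{stable} if $\ell(H_{u^3/6,d})\ge3+d/3$ for every $d$.

\subsection{Statement and proof}

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For every $F\in\mathfrak e$ there is a unique $\Phi\in\mathfrak z$ such that $\Phi|_\ev=F$ and $H^F\coloneqq e^{K_\Phi}h$ is a convex perturbation.
\item Every convex perturbation is equivalent over $\cB$ to $H^F$ for exactly one $F\in\mathfrak e$, its \emph{residue invariant}.
\item Two polynomial perturbations are equivalent over $\cA$ if and only if they have the same residue invariant.
\item If $F$ is stable, then $H^F$ is polynomial and stable. Conversely, a stable polynomial perturbation has a stable invariant. In both directions, constant coefficients correspond to $F$ being independent of $u$.
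\end{enumerate}
\end{theorem}

We first describe the action of the Hopf flows. For $\varphi\in\cO$, let $\nabla_\varphi$ be the prolongation of the flow $u_t=\varphi(u)u_1$ minus $\varphi\partial$. It is an $\cO$-linear derivation of $\cC$, and Fa\`a di Bruno's formula gives
\begin{align}\label{eq:bell}
\nabla_\varphi=\sum_{j\ge1}\varphi^{(j)}D_j,\qquad D_ju_m=\frac{(m+1)!}{(j+1)!}\,[y^{m+1}]\Big(\sum_{i\ge1}u_i\frac{y^i}{i!}\Big)^{j+1}.
\end{align}
Thus $D_j$ raises the degree by $1$ and the length by $j$. Integration by parts yields
\begin{align}\label{eq:action}
\Big\{\int P,h_f\Big\}=\int\big(\nabla_{f''}P-f'''u_1P\big),\qquad \frac{\delta}{\delta u}\{K,h_f\}=\nabla_{f''}\frac{\delta K}{\delta u}.
\end{align}

We also use the hodograph coordinates $x_j=d^jx/du^j$. That is, $x_1=1/u_1$ and $x_{j+1}=\dd x_j$, where $\dd\coloneqq u_1^{-1}\partial$. All $x_j$ have degree $-1$, and
\begin{align}
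\cA'=\cO[x_1^{\pm1},x_2,x_3,\dots],\qquad \cC=\cA'[x_2^{-1}].
\end{align}
The derivation $\nabla_\varphi$ commutes with $\dd$ and sends $x_1$ to $-\varphi'$. Hence $D_j=-\partial/\partial x_j$. In particular, the $D_j$ commute and their common kernel is $\cO$. Moreover,
\begin{align}\label{eq:inj}
D_1\text{ is injective on }\cA'_m\text{ for }m>0 .
\end{align}
We will often compare coefficients, using that a linear map from $\CC[u]$ to an $\cO$-module has a unique expression of the form $f\mapsto\sum_{i\ge0}f^{(i)}A_i$.

\begin{lemma}\label{lem:energy}
For $m\ge2$, the variational derivative is injective on $\Lambda_m(\cC)$, and $\Lambda_m(\cA')\cap\Lambda_m(\cB)=\Lambda_m(\cA)$.
\end{lemma}

\begin{proof}
For $P\in R_m$, the element
\begin{align}
T=P-\sum_{j\ge1}\sum_{i=0}^{j-1}u_{j-i}(-\partial)^i\frac{\partial P}{\partial u_j}\in R_m
\end{align}
satisfies $\partial T=u_1\,\delta P/\delta u$ and $\int T=(1-m)\int P$. The first identity shows that $T$ depends only on $\delta P/\delta u$. Both claims follow, since $\cA'\cap\cB=\cA$.
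\end{proof}

\begin{lemma}\label{lem:trivial}
Let $R=\cA'$ or $\cC$, and let $d\ge3$. Suppose that a linear map $f\mapsto X_f\in\Lambda_d(R)$ satisfies $\{X_f,h_{\tilde f}\}=\{X_{\tilde f},h_f\}$. Then there is a unique $K\in\Lambda_{d-1}(R)$ with $X_f=\{K,h_f\}$ for all $f$.

If $R=\cA'$, then $K$ is determined by $X\coloneqq X_{u^3/6}$, and $\ell(X)\ge r$ implies $\ell(K)\ge r-1$. If $X$ has a density independent of $u$, then so does $K$.
\end{lemma}

\begin{proof}
Write $\delta X_f/\delta u=\sum_{j\ge-2}f^{(j+2)}Q_j$ with $Q_j\in R_d$, and put $D_j=0$ for $j\le0$. By~\eqref{eq:action}, we have $D_iQ_j=D_jQ_i$. For $j\le0$ this gives $Q_j\in\cO$, so $Q_j=0$. The elements $Q_1,Q_2$ involve finitely many variables. Hence for large $j$ we get $D_1Q_j=D_2Q_j=0$, that is, $Q_j\in\cO[x_3,x_4,\dots]$. This ring vanishes in positive degrees, so again $Q_j=0$. Euler's identity now shows that
\begin{align}\label{eq:Q}
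Q\coloneqq\frac1{d-1}\sum_{j\ge1}x_jQ_j\in R_{d-1}\qquad\text{satisfies}\qquad D_jQ=Q_j,\quad j\ge1 .
\end{align}

It remains to show that $Q$ is a variational derivative. In the hodograph coordinates, $\int P$ becomes $\int Px_1\,du$, and $\delta/\delta u$ becomes $-\delta/\delta x$. Let $L=\sum_{j\ge1}(\partial Q/\partial x_j)\,\dd^j$ be the linearization of $Q$. Applying $\nabla_{f''}$ to its coefficients gives the linearization of $\delta X_f/\delta u$, which is self-adjoint. So the coefficients of $L-L^\dagger$ are annihilated by all $D_j$. They have degree $d$, and therefore $L=L^\dagger$.

Put $W=\sum_{j\ge1}(-\dd)^{j-1}\partial Q/\partial x_j$. Then $-\dd W=L^\dagger(1)=L(1)=0$, so $W=0$. Modulo $\dd R$ we have
\begin{align}
(1-d)Q=\sum_j x_j\frac{\partial Q}{\partial x_j}\equiv x_1W=0.
\end{align}
Thus $Q=\dd T$ for some $T\in R_{d-1}$. Adjoining a variable $x$ with $\dd x=x_1$, we compute
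\begin{align}
\frac{\delta}{\delta u}\int T=-\frac{\delta}{\delta x}\int x_1T\,du=\frac{\delta}{\delta x}\int xQ\,du=Q+L(x)=(2-d)Q .
\end{align}
By~\eqref{eq:action} and Lemma~\ref{lem:energy}, $K=(2-d)^{-1}\int T$ is a solution, and it is the only one.

For the last assertions, note that $D_1Q=\delta X/\delta u$ and $\partial T=u_1Q$. By~\eqref{eq:inj}, these equations determine $Q$ and $T$. Both $D_1$ and $\partial$ commute with $\partial/\partial u$, which gives the claim on independence of $u$. If $\ell(X)\ge r$, the first equation gives $\ell(Q)\ge r-2$. The part of $\partial$ that preserves the length, $\sum_{m\ge1}u_{m+1}\partial/\partial u_m$, is injective in positive degrees. So the second equation gives $\ell(T)\ge r-1$.
\end{proof}

By~\eqref{eq:bell}, each $D_j$ preserves the ideal $(u_1)\subset\cB$. It induces a derivation $\bar D_j$ of $\cZ$ with $\bar D_ju_2=0$. Applying~\eqref{eq:action} to the two summands of~\eqref{eq:split}, we obtain
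\begin{align}\label{eq:resequiv}
\Res\{K,h_f\}=\sum_{j\ge1}f^{(j+2)}\bar D_j\Res K .
\end{align}

\begin{lemma}\label{lem:slice}
Let $F\in\cE$, and let $A_1,A_2,\ldots\in\cZ$ be almost all zero, with $\bar D_iA_j=\bar D_jA_i$. There is a unique $\Phi\in\cZ$ such that $\Phi|_\ev=F$ and $\bar D_j\Phi=A_j$ for all $j$. If $\ell(F)\ge r$ and $\ell(A_j)\ge r+j$, then $\ell(\Phi)\ge r$. If $F$ and the $A_j$ are independent of $u$, then so is $\Phi$.
\end{lemma}

\begin{proof}
By~\eqref{eq:bell}, $\bar D_ju_m$ is a polynomial in $u_2,\dots,u_{m-1}$. It vanishes for $m\le2j$, and $\bar D_ju_{2j+1}=(2j+1)!!\,u_2^{j+1}$. So we have a homomorphism
\begin{align}
\cZ\to\cE[y_1,y_2,\dots],\qquad \Phi\mapsto\Big(\exp\big(\textstyle\sum_jy_j\bar D_j\big)\Phi\Big)\Big|_\ev .
\end{align}
Order the variables of the target as $u_2,y_1,u_4,y_2,\dots$. Up to polynomials in the earlier variables, $u_{2j}$ goes to $u_{2j}$ and $u_{2j+1}$ goes to $(2j+1)!!\,u_2^{j+1}y_j$. The homomorphism is therefore an isomorphism. It turns $\bar D_j$ into $\partial/\partial y_j$ and $|_\ev$ into evaluation at $y=0$. It preserves degree and length if $y_j$ is given degree $-1$ and length $-j$. The unique solution is $\Phi=F+\int_0^1\sum_jy_jA_j(ty)\,dt$, and it has the stated properties.
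\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) We must take $\Phi_2=F_2$. The resulting term of order $\eps^2$ is polynomial, because
\begin{align}\label{eq:order2}
\{K_s,h_f\}=-\int s'f'''u_1^2,\qquad s\in\cO .
\end{align}
Let $d\ge3$, and suppose that $\Phi_2,\dots,\Phi_{d-1}$ have been found. Let $H$ be the commuting family that they define, so that $H_{f,e}\in\Lambda_e(\cB)$ for $e<d$. By~\eqref{eq:action}, $H_{f,d}$ has a density that is a finite sum $\sum_{j\ge1}f^{(j+2)}P_j$. Hence
\begin{align}\label{eq:Aj}
\Res H_{f,d}=\sum_{j\ge1}f^{(j+2)}A_j,
\end{align}
again a finite sum. The coefficient of $\eps^d$ in $\{H_f,H_{\tilde f}\}=0$ shows that $\{H_{f,d},h_{\tilde f}\}-\{H_{\tilde f,d},h_f\}$ has a density in $\cB$. By~\eqref{eq:resequiv}, this gives $\bar D_iA_j=\bar D_jA_i$. Adding the term $\eps^d\Phi_d$ replaces $A_j$ by $A_j+\bar D_j\Phi_d$. By~\eqref{eq:split}, the new family is convex at order $\eps^d$ if and only if $\bar D_j\Phi_d=-A_j$ for all $j$. Lemma~\ref{lem:slice} provides a unique such $\Phi_d$ with $\Phi_d|_\ev=F_d$, and it has degree $d-2$.

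(2) Let $H$ be a convex perturbation. We claim that $H=Sh$ for a unique $S\in\exp\mathfrak g$, and that $S\in\exp\mathfrak g(\cA')$ if $H$ is polynomial.

Every element of $\Lambda_2(\cA)$ has the form $\int c(u)u_1^2$. By~\eqref{eq:order2}, there is a unique $s$ with $s(0)=0$ such that $X_f=H_{f,2}-\{K_s,h_f\}$ vanishes for $f=u^3/6$. Commutativity gives $\{X_f,h_{u^3/6}\}=0$ for all $f$. By~\eqref{eq:action}, \eqref{eq:inj}, and Lemma~\ref{lem:energy}, all $X_f$ vanish. So $e^{-\eps^2K_s}H$ agrees with $h$ modulo $\eps^3$. If a commuting family agrees with $h$ modulo $\eps^d$, $d\ge3$, then its coefficient of $\eps^d$ satisfies the hypothesis of Lemma~\ref{lem:trivial}. It can thus be removed in a unique way, and the claim follows by induction.

By~\eqref{eq:split}, $\mathfrak g=\mathfrak g(\cB)\oplus\{K_\Phi:\Phi\in\mathfrak z\}$. Solving order by order in $\eps$, we get a unique factorization
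\begin{align}\label{eq:factor}
S=B\,e^{K_\Phi},\qquad B\in\exp\mathfrak g(\cB),\quad\Phi\in\mathfrak z .
\end{align}
The family $e^{K_\Phi}h=B^{-1}H$ is convex, so it equals $H^F$ for $F=\Phi|_\ev$. The uniqueness of $F$ follows from that of $S$ and of~\eqref{eq:factor}.

(3) Let $Sh$ and $\tilde Sh$ be polynomial perturbations with the same invariant. Then $\tilde SS^{-1}$ lies both in $\exp\mathfrak g(\cB)$ and in $\exp\mathfrak g(\cA')$. By Lemma~\ref{lem:energy}, it lies in $\exp\mathfrak g(\cA)$. The converse is contained in (2).

(4) Let $F$ be stable, so that $F_2=0$. We show by induction that $\Phi$ is stable. Give the symbol $f^{(i)}$ the length $2-i$. The rules for $\partial$, $\Res$, and the bracket remain valid, and $h_f$ has length $2$. If $\Phi$ is stable below order $d$, then~\eqref{eq:Aj} has length at least $2+d/3$. This means that $\ell(A_j)\ge2+d/3+j$, and Lemma~\ref{lem:slice} gives $\ell(\Phi_d)\ge2+d/3$.

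In a monomial of $\cZ$ of degree $d-2$ and length $r$, the exponent of $u_2$ is at least $3r-(d-2)$. So a stable $\Phi$ contains no negative power of $u_2$. Then $K_\Phi\in\mathfrak g(\cA')$, and $H^F$ has densities both in $\cA'$ and in $\cB$. By Lemma~\ref{lem:energy}, it is polynomial. Furthermore, the operation
\begin{align}\label{eq:main-action}
\Big\{\int P,h_{u^3/6}\Big\}=\int(D_1P-u_1P)
\end{align}
raises the length by $1$. Stable elements of $\mathfrak g$ therefore preserve the stability of the main Hamiltonian, and $H^F$ is stable.

Conversely, let $H$ be stable and polynomial. Its term of order $\eps^2$ is zero. By Lemma~\ref{lem:trivial} and the previous remark, every step in the construction of $S$ in (2) is stable. The projection $K\mapsto K_{\Res K}$ preserves stability, so~\eqref{eq:factor} can be solved within the stable subgroup. Hence $F$ is stable. In both directions, each step also preserves independence of $u$.
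\end{proof}

\begin{remark}
If $F$ is independent of $u$, then $H^F$ is tau-symmetric. Indeed, $\partial/\partial u$ commutes with $e^{K_\Phi}$, so $\delta H_f/\delta u$ is a density of $H_{f'}$. The variational derivative of $\{H_f,H_{\tilde f}\}=0$ says that the derivative of this density along the flow of $H_{\tilde f}$ is symmetric in $f$ and $\tilde f$.
\end{remark}

\section{Realization on the moduli space of curves}

\subsection{Definition}

\subsubsection{Stable systems}
All (co)homology is taken with complex coefficients, and $\pi$ denotes the forgetful maps. A \emph{stable system} is a collection of classes
\begin{align}
Z_g\in\bigoplus_{k\ge0,\ 3k+9\le g}H^{6g-6-2k}(\oM_g),\qquad g\ge2,
\end{align}
subject to the following conditions. We set $Z_{0,n}=1$, $Z_{1,n}=0$, and $Z_{g,n}=\pi^*Z_g$ for $g\ge2$.
\begin{itemize}
\item The pull-back of $Z_g$ to $\oM_{g-1,2}$ is zero.
\item For $1\le i\le g-1$, the pull-back of $Z_g$ to $\oM_{i,1}\times\oM_{g-i,1}$ is $Z_{i,1}\otimes Z_{g-i,1}$.
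\end{itemize}
It follows that the pull-back of $Z_{g,n}$ to the space $\oM_\Gamma$ of a stable graph $\Gamma$ is the class $Z_\Gamma$, defined as $\bigotimes_vZ_{g(v),n(v)}$ if $\Gamma$ is a tree and as $0$ otherwise.

\subsubsection{The hierarchy of a stable system}
The classes $Z_{g,n}$ will play the role of $\lambda_gc_{g,n}$ in~\cite{Bur}, although we do not claim that they are divisible by $\lambda_g$. For a polynomial in $a_1,\dots,a_n$, considered modulo $a_1+\dots+a_n$, we define a functional by linearity from $\langle a_1^{m_1}\cdots a_n^{m_n}\rangle=\int u_{m_1}\cdots u_{m_n}$. For $f=u^{p+2}/(p+2)!$, $p\ge0$, we set
\begin{align}\label{eq:DR}
H^Z_f\coloneqq\sum_{g\ge0,\ n\ge2}\frac{\eps^{2g}}{n!}\Big\langle\int_{\oM_{g,n+1}}\psi_0^p\,Z_{g,n+1}\,\DR_g(0,a_1,\dots,a_n)\Big\rangle ,
\end{align}
and $H^Z_f\coloneqq h_f$ for $\deg f\le1$. On the locus of compact type, Hain's formula~\cite{Hain} reads $\DR_g(a)=\theta(a)^g/g!$, where the divisor $\theta(a)$ is quadratic in $a$. As $Z_{g,n+1}$ annihilates the cycles supported off this locus, the integral in~\eqref{eq:DR} is a homogeneous polynomial of degree $2g$.

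These Hamiltonians commute by Buryak's argument, which we recall. Consider two markings $0,0'$ of weight zero. By~\cite{BSSZ}, in the form used in~\cite{Bur}, the class
\begin{align}
\sum\frac{k_1\cdots k_r}{r!}\,\DR_{g_1}(0,a_I,-k_1,\dots,-k_r)\boxtimes\DR_{g_2}(0',a_J,k_1,\dots,k_r)
\end{align}
is symmetric in $0$ and $0'$. Here $\boxtimes$ glues the last $r$ points. The sum runs over $I\sqcup J=\{1,\dots,n\}$, $r\ge1$, $g_1+g_2+r-1=g$, and $k_i>0$ with $\sum k_i=\sum_{i\in I}a_i$. Integrate this identity against $\psi_0^p\psi_{0'}^{p'}Z_{g,n+2}$. The terms with $r\ge2$ vanish. The terms with $r=1$ factorize and give the Fourier coefficients of the equation $\{H^Z_f,H^Z_{\tilde f}\}=0$. So $H^Z$ is a polynomial perturbation.

By the dilaton equation, the coefficient of $\eps^{2g}$, $g\ge2$, in its main Hamiltonian is
\begin{align}\label{eq:DRmain}
\sum_n\frac{2g-2+n}{n!}\Big\langle\int_{\oM_{g,n}}Z_{g,n}\,\DR_g(a_1,\dots,a_n)\Big\rangle .
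\end{align}
The component of $Z_g$ of dimension $k$ contributes only for $n=g-k$, and then $n\ge3+2g/3$. If some $a_i$ is zero, the integrand is a pull-back under a forgetful map, so the integral is divisible by $a_1\cdots a_n$. Thus $H^Z$ is stable and has constant coefficients.

\subsection{Statement and proof}

\begin{theorem}\label{thm:geo}
\leavevmode
\begin{enumerate}
\item A stable system given in genera less than $g$ extends to genus $g$. The extensions form a torsor under $\bigoplus_{3k+9\le g}H_{2k}(\cM_g)$.
\item Every stable polynomial perturbation with constant coefficients is equivalent over $\cA$ to $H^Z$ for exactly one stable system $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the theorems of Harer~\cite{Har} and Madsen--Weiss~\cite{MW}, with the range of~\cite{Bol}: the map $\CC[\kappa_1,\kappa_2,\dots]\to H^*(\cM_g)$ is an isomorphism in cohomological degrees at most $(2g-2)/3$.

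(1) Fix $k$ with $3k+9\le g$, and put $m=6g-6-2k$. Deligne's weight spectral sequence~\cite{Del} (see~\cite{PW} for the case of $\cM_g$),
\begin{align}
E_1^{r,m}=\bigoplus_{|E(\Gamma)|=r}\big(H^m(\oM_\Gamma)\otimes\det E(\Gamma)\big)^{\operatorname{Aut}\Gamma}\ \Longrightarrow\ H_c^{r+m}(\cM_g),
\end{align}
degenerates at $E_2$. Its first differential is the alternating sum of the pull-backs.

For the graphs with one edge, the classes $Z_\Gamma$ are determined by the lower genera. Components of dimensions $k_1,k_2$ in genera $i,g-i$ contribute to $k=k_1+k_2+3$, and this $k$ again satisfies $3k+9\le g$. For a graph $\Gamma$ with two edges, the pull-backs from its two contractions both equal $Z_\Gamma$. So the prescribed boundary values form a cocycle in $E_1^{1,m}$. The group $E_2^{1,m}$ is a subquotient of $H_c^{m+1}(\cM_g)\cong H_{2k-1}(\cM_g)=0$, and hence an extension exists. Two extensions differ by an element of $E_2^{0,m}$, which is the image of $H_{2k}(\cM_g)\cong H_c^m(\cM_g)$ in $H^m(\oM_g)$. This map is injective, because the $\kappa$-classes extend to $\oM_g$.

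(2) We compute how the residue invariant changes when a class $z\in H_{2k}(\cM_g)$ is added to $Z_g$. Define $c_j(u_2,u_3,\dots)\in\cZ$ by the formal Laplace expansion
\begin{align}\label{eq:laplace}
\sqrt{\frac{u_2}{2\pi\psi}}\int\exp\Big(-\frac1\psi\sum_{m\ge2}u_m\frac{\eta^m}{m!}\Big)d\eta=\exp\Big(-\sum_{j\ge1}c_j\psi^j\Big).
\end{align}
Such coefficients also accompany the $\kappa$-classes in~\cite{Eyn}. The element $c_j$ has degree $0$ and length $-j$, so $u_2^{3j}c_j$ is a polynomial. Each $\bar D_i$ changes the integrand of~\eqref{eq:laplace} by a total derivative, so $\bar D_ic_j=0$. We set
\begin{align}
\Phi_z\coloneqq u_2^{g-1}\int_z\exp\Big(\sum_{j\ge1}c_j\kappa_j\Big).
\end{align}
This is a polynomial in $u_2,u_3,\dots$ of degree $2g-2$ and length $g-1-k$. We claim that, for $n=g-k$,
\begin{align}\label{eq:colehopf}
\frac1{n!}\Big\langle\int_z\pi_*\DR_g(a_1,\dots,a_n)\Big\rangle=\int u_2\Phi_z .
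\end{align}

Over $\cM_g$, the divisor $\theta(a)$ is pulled back from the $n$-th fiber power of the universal curve, where it equals $\frac12\sum_ia_i^2\psi_i-\sum_{i<j}a_ia_j\Delta_{ij}$. Here $\psi_i$ are the relative canonical classes and $\Delta_{ij}$ are the diagonals. We use this formula for arbitrary $a$ and expand $e^{t\theta(a)}$ in connected clusters, as in~\cite{PP}. The relations
\begin{align}
\Delta_{ij}^2=-\psi_i\Delta_{ij}=-\psi_j\Delta_{ij},\qquad \Delta_{ij}\Delta_{jl}=\Delta_{ij}\Delta_{il}
\end{align}
express it as a sum, over the set partitions of $\{1,\dots,n\}$, of products $\prod_B\Delta_B\,w_{|B|}(a_B;\psi_B)$. Here $\Delta_B$ is the small diagonal of a block $B$, and the $w_r$ are universal power series in $t$.

Let $w(\psi)$ be obtained from $\sum_{r\ge1}w_r/r!$ by replacing $a_1^{m_1}\cdots a_r^{m_r}$ with $u_{m_1}\cdots u_{m_r}$. By the exponential formula, the same replacement turns $\sum_n\pi_*e^{t\theta(a)}/n!$ into $\exp(\pi_*w(\psi))$. To find $w$, we specialize $\psi_i=\psi$ and $\Delta_{ij}=-\psi$. This respects the relations and sends $\theta(a)$ to $\frac12\psi(\sum a_i)^2$. We obtain the Cole--Hopf formula
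\begin{align}
e^{-w/\psi}=e^{t\psi\partial^2/2}\,e^{-u/\psi}.
\end{align}

The right-hand side is the formal Gaussian average of $e^{-u(x+\eta)/\psi}$, where $\eta$ has variance $t\psi$. We move its center to the formal solution $y$ of $x=y+tu'(y)$ and apply~\eqref{eq:laplace}. With all jets evaluated at $y$, this gives
\begin{align}
w=u+\frac t2u_1^2+\frac\psi2\log(1+tu_2)+\sum_{j\ge1}c_j(u_2+t^{-1},u_3,\dots)\,\psi^{j+1}.
\end{align}
Now $\pi_*1=0$, $\pi_*\psi=2g-2$, $\pi_*\psi^{j+1}=\kappa_j$, and $dx=(1+tu_2)\,dy$. Therefore
\begin{align}
\int\Big(\int_z e^{\pi_*w}\Big)dx=t^g\int(u_2+t^{-1})\,\Phi_z(u_2+t^{-1},u_3,\dots)\,dy .
\end{align}
The coefficient of $t^g$ is~\eqref{eq:colehopf}.

By~\eqref{eq:DRmain}, adding $z$ changes the main Hamiltonian at order $\eps^{2g}$ by $(2g-2+n)\int u_2\Phi_z$. On the other hand, \eqref{eq:bell} gives
\begin{align}
D_1=u_1^2\frac\partial{\partial u_1}+u_1\sum_{m\ge2}(m+1)u_m\frac\partial{\partial u_m}+\bar D_1 .
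\end{align}
As $u_2\Phi_z$ has degree $2g$ and length $n$, formula~\eqref{eq:main-action} yields
\begin{align}\label{eq:match}
\{K_{\Phi_z},h_{u^3/6}\}=(2g-2+n)\int u_2\Phi_z .
\end{align}
The change of $H^Z$ at order $\eps^{2g}$ satisfies the hypothesis of Lemma~\ref{lem:trivial} with $R=\cA'$. By that lemma and~\eqref{eq:match}, it equals $\{K_{\Phi_z},h_f\}$ for every $f$. Consequently, the residue invariant is unchanged below order $\eps^{2g}$, and its coefficient of $\eps^{2g}$ changes by $\Phi_z|_\ev$.

Finally, put $b_j=u_{2j+2}/u_2^{j+1}$. By~\eqref{eq:laplace}, $c_j|_\ev$ is a nonzero multiple of $b_j$ plus a polynomial in $b_1,\dots,b_{j-1}$. The stable, $u$-independent coefficients of $\eps^{2g}$ in $\mathfrak e$ are spanned by the monomials $u_2^{g-1}\prod b_j^{m_j}$ with $3\sum jm_j+9\le g$. By the Madsen--Weiss theorem, $z\mapsto\Phi_z|_\ev$ is an isomorphism from $\bigoplus_{3k+9\le g}H_{2k}(\cM_g)$ onto this space. By (1) and induction on $g$, the residue invariant of $H^Z$ thus defines a bijection between stable systems and stable $u$-independent elements of $\mathfrak e$. Parts (3) and (4) of Theorem~\ref{thm:main} complete the proof.
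\end{proof}

For example, the class of a point in $\cM_g$, $g\ge9$, has $\Phi_z=u_2^{g-1}$. By~\eqref{eq:match}, the invariant $F=\eps^{2g}u_2^{g-1}$ defines a polynomial tau-symmetric hierarchy with main Hamiltonian
\begin{align}
\int\Big(\frac{u^3}6+(3g-2)\,\eps^{2g}u_{xx}^g+O(\eps^{4g})\Big)dx .
\end{align}

\begin{thebibliography}{99}

\bibitem{ALM} A.~Arsie, P.~Lorenzoni, A.~Moro, \emph{On integrable conservation laws}, Proc. R. Soc. A 471 (2015).

\bibitem{BLS} X.~Blot, D.~Lewa\'nski, S.~Shadrin, \emph{On the strong DR/DZ equivalence conjecture}, arXiv preprint (2024).

\bibitem{BSS} X.~Blot, A.~Sauvaget, S.~Shadrin, \emph{The master relation for polynomiality and equivalences of integrable systems}, arXiv preprint (2024).

\bibitem{Bol} S.~K.~Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem{Bur} A.~Buryak, \emph{Double ramification cycles and integrable hierarchies}, Comm. Math. Phys. 336 (2015).

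\bibitem{BR} A.~Buryak, P.~Rossi, \emph{Deformations of the Riemann hierarchy and the geometry of $\oM_{g,n}$}, arXiv preprint (2025).

\bibitem{BSSZ} A.~Buryak, S.~Shadrin, L.~Spitz, D.~Zvonkine, \emph{Integrals of $\psi$-classes over double ramification cycles}, Amer. J. Math. 137 (2015).

\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Dub} B.~Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour}, Comm. Math. Phys. 267 (2006).

\bibitem{DLYZ} B.~Dubrovin, S.-Q.~Liu, D.~Yang, Y.~Zhang, \emph{Hodge integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary PDEs}, Adv. Math. 293 (2016).

\bibitem{Eyn} B.~Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. 8 (2014).

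\bibitem{Hain} R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, Handbook of Moduli, Vol.~I, International Press, 2013.

\bibitem{Har} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem{HI} F.~Hern\'andez Iglesias, \emph{A proof of the Hodge universality conjecture at nonzero dispersion}, arXiv:2609.11469.

\bibitem{LZ} S.-Q.~Liu, Y.~Zhang, \emph{On quasi-triviality and integrability of a class of scalar evolutionary PDEs}, J. Geom. Phys. 57 (2006).

\bibitem{MW} I.~Madsen, M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem{PP} R.~Pandharipande, A.~Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, Pure Appl. Math. Q. 17 (2021).

\bibitem{PZ} R.~Pandharipande, D.~Zvonkine, \emph{Cohomological field theories with non-tautological classes}, Ark. Mat. 57 (2019).

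\bibitem{PW} S.~Payne, T.~Willwacher, \emph{Weight 2 compactly supported cohomology of moduli spaces of curves}, Duke Math. J. 173 (2024).

\bibitem{Tel} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\end{thebibliography}

\end{document}
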